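\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\xx}{\mathbf x}
\newcommand{\nn}{\mathbf n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\rr}{\varrho}
\newcommand{\ka}{\kappa}
\newcommand{\fin}{\begin{flushright}\it Q.E.D.\end{flushright}}

\begin{document}

\title[Stability of the negative-tension brane]{The non-linear stability of the negative-tension Minkowski brane in the Anti-de Sitter cosmology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein vacuum equations near the slab $0<z\le1$ of the Poincar\'e chart of $AdS^5$. The conformal infinity $z=0$ is reflecting, and $z=1$ is a brane of negative tension on which the Israel condition is imposed. We prove that this universe is non-linearly stable, without any symmetry assumption. Every small smooth perturbation of the initial data, compactly supported in the directions of the brane, generates a global solution that converges to the Anti-de Sitter metric, and the brane is causally geodesically complete. The perturbation consists of a massless radion, which decays like $|t|^{-1}$, and of a Kaluza-Klein tower, which decays like $|t|^{-3/2}$ inside the light cone. The proof uses a gauge in which the Einstein equations become radial wave equations in $2$, $4$ and $6$ extra dimensions, with a regular non-linearity. We also construct an infinite-dimensional family of admissible data.
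\end{abstract}

\maketitle

\section{Introduction}

In the cosmology of Randall and Sundrum \cite{RS}, our universe is a Minkowski brane that bounds a region of the Anti-de Sitter space-time $AdS^5$. Physicists have studied the linear fluctuations of these models in great detail, but the non-linear problem has been treated rigorously only for short times. Local solutions with a prescribed conformal infinity were constructed by Friedrich \cite{Fr} and by Enciso and Kamran \cite{EK}, and local solutions with an umbilic boundary by Fournodavlos and Smulevici \cite{FS}. For long times, a reflecting infinity is usually a source of instability. This is conjectured for the global Anti-de Sitter space \cite{BiR}, and Moschidis has proved it for the spherically symmetric Einstein-massless Vlasov system \cite{Mo}; see also \cite{KM}.

This paper concerns the Minkowski brane with a negative tension. The bulk and its unperturbed metric are
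$$
\mathcal B:=\RR_t\times\RR^3_\xx\times]0,1]_z,\qquad g_0:=z^{-2}(\eta+dz^2),\qquad \eta:=-dt^2+d\xx^2 .
$$
We look for metrics $g$ on $\mathcal B$ whose conformal infinity $z=0$ is the Minkowski space-time, and which satisfy
\begin{equation}\label{E}
E:=\mathrm{Ric}(g)+4g=0\ \text{ in }\mathcal B,\qquad K=g\ \text{ on }\{z=1\}.
\end{equation}
Here $K$ is the second fundamental form for the unit normal that points into the bulk. The second equation is the Israel junction condition for a $Z_2$-symmetric brane with the critical negative tension.

Bachelot \cite{Ba} investigated the Klein-Gordon equation on this background. He expanded its solutions in a discrete Kaluza-Klein tower, proved that they decay like $|t|^{-3/2}$, and left open the non-linear stability of the brane. We solve this problem. \emph{Any small smooth perturbation of the data of $g_0$, compactly supported in $\xx$, gives a solution of \eqref{E} on the whole of $\mathcal B$, and $z^2g$ tends to $z^2g_0$ in $C^1$, up to both boundaries, at the rate $|t|^{-1}$.} The precise statement is Theorem \ref{main}.

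We know of no earlier non-linear stability theorem for a Randall-Sundrum brane. The closest results concern products of a Minkowski space with a closed manifold: those of Andersson, Blue, Wyatt and Yau \cite{ABWY} in high dimension, and of Huneau, Stingo and Wyatt \cite{HSW} for $\RR^{1+3}\times S^1$. There the fibre has no boundary and the cosmological constant is zero. In our case the equations are singular at $z=0$, and in the usual wave gauge their singular part is not diagonal \cite{EK}. Moreover the brane can move. Its position is a massless field, the radion \cite{CGR}, which does not appear in the scalar model of \cite{Ba}. The radion decays only like $|t|^{-1}$ and it modifies the masses of the whole tower, so the interaction is long range.

In the following part we introduce the gauge $\square_gx^\mu=0$, $\square_g\zeta=6|\nabla\zeta|$, where $\zeta=z^{-2}$. It is invariant under the translations of $\zeta$, and a constant radion is exactly such a translation. For this reason the reduced equations are regular at $z=0$, and the undifferentiated radion occurs only in their coefficients. Their linear part consists of the three decoupled operators known in the 't~Hooft-Feynman gauge \cite{Lim}. Our parametrization of the radion is close to the ansatz of Bagger and Redi \cite{BR}, and we treat the brane as in \cite{FS}.

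In part 3 we solve the mixed problem locally. We borrow from \cite{Ba} the idea of regarding $z$ as a radius in a space of higher dimension.

Part 4 contains the stability theorem. We use the hyperboloidal method of Klainerman \cite{Kl}, with the hierarchy of estimates of LeFloch and Ma \cite{LM} and the conformal energy of Ma and Huang \cite{MH}. We never expand in Kaluza-Klein modes. A non-linear average in $z$ isolates the radion, and an energy in $z$ along the time-like rays controls the whole tower at once.

In part 5 we solve the constraint equations, to show that there are many data to which the theorem applies. The geometric computations are gathered in an appendix.

\section{The Einstein equations in the bulk}

We write $x=(x^\mu)=(t,\xx)$, $r=|\xx|$ and $\square=\eta^{\mu\nu}\pa_\mu\pa_\nu$. A prime denotes $\pa_z$, and $\pa_x$ is any of the $\pa_\mu$. The symbols $\langle\cdot,\cdot\rangle$, $\nabla$, $\square_g$ refer to $g$, and $\square_g$ always acts on scalars. We put $\zeta:=z^{-2}$ and describe $g$ by its inverse in the coordinates $(x,\zeta)$:
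\begin{equation}\label{param}
g^{\zeta\zeta}=4R^2,\quad g^{\zeta\mu}=a^\mu,\quad g^{\mu\nu}=\frac{m^{\mu\nu}}R,\qquad R=\zeta+\ph,\quad m^{\mu\nu}=\eta^{\mu\nu}+h^{\mu\nu}.
\end{equation}
The unknown is $u=(u_0,u_1,u_2):=(\ph,a,h)$, and $u=0$ corresponds to $g_0$. We also put
$$
\rr:=1+z^2\ph,\qquad \bar u:=(z^2\ph,\,za,\,h),\qquad \nn:=\frac{\nabla\zeta}{2R}=2R\pa_\zeta+\frac{a^\mu}{2R}\pa_\mu .
$$
In the coordinates $(x,z)$, the inverse of $z^2g$ has the components $\rr^2$, $-za^\mu/2$ and $m^{\mu\nu}/\rr$. It is thus a smooth function of $\bar u$, which will always be small.

A function $f$ is \emph{of type $k$} if $z^{-2k}f$ extends to a smooth even function of $z\in[-1,1]$. We say that $u$ is \emph{regular} if each $u_k$ is of type $k$ and
\begin{equation}\label{BC}
\ph'=0,\qquad a=0,\qquad h'=0\qquad\text{on }\{z=1\}.
\end{equation}
Then $z^2g$ is smooth up to $z=0$ and induces $\eta$ there. On the brane we have $K^{\mu\nu}=-R\,\pa_\zeta(m^{\mu\nu}/R)=g^{\mu\nu}$, which is the Israel condition. Conversely, the Israel condition gives \eqref{BC} in Gaussian coordinates. Likewise a metric in the Fefferman-Graham form $z^{-2}(dz^2+\eta+\text{type }2)$ has components of the required types.

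An \emph{admissible datum} of radius $r_0$ is a regular $\mathring u$, defined for $|t|\le1$ and zero for $r\ge r_0$, whose tensor $E$ vanishes to infinite order on $\{t=0\}$. This is a short way of prescribing Cauchy data that satisfy the constraint equations and the corner conditions of all orders. The \emph{size} of the datum is $\ep:=\sum_k\|z^{-2k}\mathring u_k\|_{C^{30}}$.

We now introduce the gauge functions and two tensors that vanish for $g_0$:
$$
\cC^\mu:=\square_gx^\mu,\qquad \cC^\zeta:=\square_g\zeta-12R,
$$
$$
S:=\nabla^2\zeta-2R(g+\nn\otimes\nn),\qquad S^\mu:=\nabla^2x^\mu+\nn\otimes dx^\mu+dx^\mu\otimes\nn .
$$
For five functions $\Xi=(\Xi^\mu,\Xi^\zeta)$ we define the symmetric tensor
$$
(\cD\Xi)^{\alpha\beta}:=\tfrac12\big(g^{\alpha\gamma}\pa_\gamma\Xi^\beta+g^{\beta\gamma}\pa_\gamma\Xi^\alpha\big)+\ell^{\alpha\beta},
$$
where $\ell^{\zeta\zeta}=0$, $\ell^{\zeta\mu}=2R\,\Xi^\mu$ and $\ell^{\mu\nu}=g^{\mu\nu}\Xi^\zeta/2R$. With $\hat E:=E+\cD\cC$, the following identities hold for any metric \eqref{param}. They are proved in the Appendix.
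\begin{align}
\square_g\ph-4\nn\ph&=\frac1{4R}\big(\langle S,S\rangle-4\langle\nabla\ph,\nabla\ph\rangle+\hat E^{\zeta\zeta}\big),\label{e0}\\
\square_ga^\mu-2\nn a^\mu&=2\langle S,S^\mu\rangle+2\hat E^{\zeta\mu},\label{e1}\\
\square_gh^{\mu\nu}&=g^{\mu\nu}(\square_g\ph-4\nn\ph)+2R\big(\langle S^\mu,S^\nu\rangle+\hat E^{\mu\nu}\big)\label{e2}\\
&\quad+\frac1R\big(2\langle\nabla\ph,\nabla h^{\mu\nu}\rangle-2g^{\mu\nu}\langle\nabla\ph,\nabla\ph\rangle-a^\mu a^\nu\big).\notag
\end{align}

Given an admissible datum, we fix $\theta\in C_0^\infty(]-1,1[)$ equal to $1$ near $0$, and we put $F:=\theta(t)\,\cC[\mathring u]$. We shall impose the gauge $\cC=F$. The \emph{reduced system} is
\begin{equation}\label{red}
E+\cD(\cC-F)=0 ,
\end{equation}
and $\mathring u$ satisfies it to infinite order on $\{t=0\}$.

To describe this system, let $P$ be the collection of the quantities
$$
z^{-k}\pa_xu_k,\quad z^{-k}u_k'\quad(k=0,1,2),\qquad z^{-2}a .
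$$
Let $M$ be the same collection with $\pa_x\ph$ removed. Finally let
\begin{equation}\label{Pk}
\cP_k:=\rr^{-3}m^{\mu\nu}\pa_\mu\pa_\nu-\rr^{-2}za^\mu\pa_\mu\pa_z+\pa_z^2+\Big(3-\frac{2k+2}{\rr}\Big)\frac1z\,\pa_z .
\end{equation}

\begin{Theorem}\label{struct}
For regular $u$, the function $\cC^\mu$ is of type $3$, and $\cC^\zeta$ is of type $1$ and vanishes on the brane. The system \eqref{red} is equivalent to
\begin{equation}\label{sys}
\cP_ku_k=z^{k+2}Q_k(\bar u)(P,P)+z^k\Phi_k(x,z,\bar u),\qquad k=0,1,2 .
\end{equation}
Here $Q_k(\bar u)$ is a quadratic form that depends smoothly on $\bar u$. When $a=0$ and $h=0$, the part of $Q_0$ that is quadratic in $\pa_x\ph$ is a multiple of $\eta^{\mu\nu}\pa_\mu\ph\,\pa_\nu\ph$. The function $\Phi_k$ is smooth, vanishes outside the support of $F$, and is $O(\ep)$ in $C^{22}$. Moreover $z^{-k}\Phi_k$ is a smooth function of $(x,z^2,\ph,z^{-2}a,h)$.
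\end{Theorem}

For $U_k:=z^{-2k}u_k$, the system reads
\begin{equation}\label{lift}
U_k''+\frac{2k+1}z\,U_k'=\Gamma_k,
\end{equation}
where
\begin{multline*}
\Gamma_k:=-\rr^{-3}m^{\mu\nu}\pa_\mu\pa_\nu U_k+\big(\rr^{-2}a^\mu\pa_\mu-(2k+2)\rr^{-1}\ph\big)(z\pa_z+2k)U_k\\
+z^{2-k}Q_k(\bar u)(P,P)+z^{-k}\Phi_k .
\end{multline*}
The left side of \eqref{lift} is the radial Laplacian of $\RR^{2k+2}$. The right side is a smooth function of $x$, $z$, $U$ and the derivatives of $U$. It is invariant under the reflection $z\mapsto-z$, because \eqref{red} involves $z$ only through $\zeta$.

For $\bar u=0$, the equation $\cP_ku_k=0$ is the equation of \cite{Ba} with the potential $(k^2-\frac14)z^{-2}$, for the unknown $z^{\frac12-k}u_k$. Its modes of mass $\lambda>0$ have the profile $z^kJ_k(\lambda z)$. For each $k$, \eqref{BC} selects the zeros of $J_1$, which form the tower found in \cite{Ba}. For $k=0$ there is also the constant profile, of mass zero. This is the radion.

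\medskip
{\it Proof of Theorem \ref{struct}.}
In the coordinates $(x,\zeta)$ we have $\sqrt{|g|}=R\vartheta/2$, where $\vartheta:=|\det(m^{\mu\nu}-a^\mu a^\nu/4R)|^{-1/2}$. Hence
\begin{equation}\label{Cform}
\begin{aligned}
R\,\cC^\mu&=\vartheta^{-1}\big[\pa_\nu(\vartheta m^{\mu\nu})+\pa_\zeta(R\vartheta a^\mu)\big],\\
R\,\cC^\zeta&=\vartheta^{-1}\big[\pa_\nu(R\vartheta a^\nu)+4R^3\pa_\zeta\vartheta\big]+12R^2\pa_\zeta\ph .
\end{aligned}
\end{equation}
The function $\vartheta-1$ is of type $2$. The operator $\pa_\zeta=-\frac12z^3\pa_z$ raises the type by one, and it maps type $0$ to type $2$. Together with \eqref{BC}, this gives the first assertion.

We call \emph{frame components} the components relative to $z\pa_\mu$, $z\pa_z$. Since $z^2g$ is a smooth function of $\bar u$, the frame components of $z^2S$ and $z^{-1}S^\mu$ are affine in $z\pa_{x,z}\bar u$, with coefficients smooth in $\bar u$. They are therefore of the form $f(\bar u)+z^3\cdot(\text{linear form in }P)$.

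If $a=0$ and $\ph$, $h$ are constant, then $g=R\,(m^{-1})_{\mu\nu}dx^\mu dx^\nu+dR^2/4R^2$ is the Anti-de Sitter metric, and $S=S^\mu=0$. So $f$ vanishes for $a=0$. As $za=z^3\cdot z^{-2}a$, all these components are $z^3$ times linear forms in $P$. The same is true of $z^2\cC^\zeta=z^2\,\mathrm{tr}\,S$ and of $z^{-1}\cC^\mu=z^{-1}(\mathrm{tr}\,S^\mu-a^\mu/R)$.

We substitute \eqref{e0} in \eqref{e2} and multiply \eqref{e0}--\eqref{e2} by $R$. Apart from the terms in $\hat E$, the right sides take the form $z^{k+2}Q(\bar u)(P,P)$. On the left we have
\begin{multline*}
R\big(\square_g-(4-2k)\nn\big)=m^{\mu\nu}\pa_\mu\pa_\nu+2Ra^\mu\pa_\mu\pa_\zeta+4R^3\pa_\zeta^2+4(k+1)R^2\pa_\zeta\\
+R\,\cC^\alpha\pa_\alpha-(2-k)a^\mu\pa_\mu .
\end{multline*}
The first four terms add up to $\rr^3\cP_k$, and the last two contribute to $Q_k$. The assertion on $Q_0$ follows from Lorentz covariance: $\eta$ is, up to a factor, the only invariant quadratic form.

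It remains to insert $\hat E=\cD F$. This adds to the three equations, respectively,
$$
\tfrac12R\,\nn F^\zeta,\qquad 2R^2(\nn+2)F^\mu+R\langle\nabla x^\mu,\nabla F^\zeta\rangle,
$$
$$
m^{\mu\nu}(\tfrac12\nn+1)F^\zeta+R^2\big(\langle\nabla x^\mu,\nabla F^\nu\rangle+\langle\nabla x^\nu,\nabla F^\mu\rangle\big).
$$
Write $F^\zeta=z^2f$. Then $(\frac12\nn+1)F^\zeta=z^4\big(-\ph f-\rr f'/2z+a^\mu\pa_\mu f/4\rr\big)$, and $f'/z$ is smooth. For the other terms the stated form follows by counting the powers of $z$.
\fin

\section{Regular solutions of the mixed problem}

We first fix $x$ and define norms in the variable $z$. Let $\|\cdot\|$ be the norm of $L^2(]0,1[,z\,dz)$. For a quantity $v$ attached to the index $k$, such as a derivative of $u_k$, we put
$$
|v|_0:=\|z^{-k}v\|,\qquad |v|_1:=\|z^{-k}v'\| .
$$
For a collection of components we add the norms. The Hardy and Cauchy-Schwarz inequalities give
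\begin{equation}\label{hardy}
|v|_0+\|z^{-k-1}v\|+\sup_z|z^{-k}v|\lesssim|v|_1\qquad(k\ge1,\ v|_{z=0}=0).
\end{equation}
By integrating $(z^2f^2)'$ we also get
\begin{equation}\label{sup}
\sup_z|zf|\lesssim\|f\|+\|zf'\| .
\end{equation}

Let $Z$ denote a translation $\pa_\mu$ or a boost $L_i=x^i\pa_t+t\pa_i$. These fields act on each component of $u$ as on a scalar, and they preserve \eqref{BC}. A word $Z^I$ has \emph{order $(n,j)$} if it has at most $n$ letters, of which at most $j$ are boosts. The commutator of a boost and a translation is a translation, up to sign, or zero. Summing over the words of order $(n,j)$, we define the following functions of $x$:
$$
V_{n,j}:=\sum\big(|Z^Iu|_0+|Z^Iu|_1\big),\qquad p_{n,j}:=\sum\|Z^IP\|,\qquad \Pi_{n,j}:=\sum\sup_z|zZ^IP| .
$$
We omit $j$ when $j=n$. By \eqref{hardy} and \eqref{sup},
\begin{equation}\label{basic}
\sup_z|z^{-1}Z^I\bar u|\lesssim V_{n,j},\qquad p_{n,j}\lesssim V_{n+1,j}.
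\end{equation}

\begin{Lemma}\label{comm}
Let $u$ be a regular solution of \eqref{sys} in a region where $F=0$, and let $Z^I$ have order $(n,j)$. Then $\cF_I:=\cP_kZ^Iu_k$ is a finite sum of terms. Each term is the product of a smooth function of $\bar u$, of some factors $Z^J\bar u$, called \emph{spectators}, and of one of the following \emph{cores}:
\begin{itemize}
\item[(a)] $z^2Z^{J_1}\ph$ times $\square Z^{J_2}u_k$ or $z^{-1}Z^{J_2}u_k'$, with $J_1$ not empty;
\item[(b)] $Z^{J_1}(h,za)$ times $\pa_x^2Z^{J_2}u_k$ or $\pa_xZ^{J_2}u_k'$, with $|J_2|\le n-1$;
\item[(c)] $z^{k+2}Z^{J_1}P\,Z^{J_2}P$.
\end{itemize}
In each term the orders of the words add up to at most $(n,j)$. If $J_i$ has order $(n_i,j_i)$, the norms $|\cdot|_0$ of the three cores are bounded, up to a constant, by
\begin{equation}\label{cores}
\begin{gathered}
\big(|Z^{J_1}\ph|_0+|Z^{J_1}\ph|_1\big)\big(|\square Z^{J_2}u|_0+|Z^{J_2}u|_1\big),\\
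|Z^{J_1}(a,h)|_1\;p_{n_2+1,j_2},\qquad \Pi_{n_1,j_1}\,p_{n_2,j_2}.
\end{gathered}
\end{equation}
Moreover
\begin{equation}\label{ell}
\Pi_{n,j}\le Cp_{n+1,j}+C(V_n)\,(V_n+\Pi_{[n/2]})\,p_{n+1}.
\end{equation}
In particular, if $V_{n+2}$ is small, then $\Pi_n\lesssim p_{n+1}$ and $\Pi_{n,j}\lesssim V_{n+2,j}+V_{n+2}^2$.
\end{Lemma}

{\it Proof.}
We write $m=\eta+h$ in \eqref{Pk} and apply the Leibniz rule to \eqref{sys}. Since $Z$ commutes with $\square$ and $\pa_z$, we get the list of cores. The bounds \eqref{cores} follow from \eqref{hardy} and \eqref{sup}.

For \eqref{ell} we apply \eqref{sup} to $Z^IP$. We have $\|z(Z^IP)'\|\lesssim p_{n+1,j}+\sum_k\|z^{1-k}Z^Iu_k''\|$. By \eqref{sys}, $z^{1-k}u_k''$ is the sum of $z^3Q_k(P,P)$ and of a linear form in $P$ and $z\pa_xP$, with coefficients smooth in $\bar u$. We apply $Z^I$ and use \eqref{basic}.
\fin

Next we record the energy identity. Let $\omega_k:=z^{1-2k}\rr^{k-2}$ and $T_kv:=\omega_k^{-1}(\omega_k\rr^3v')'$. A direct computation gives
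\begin{equation}\label{div}
\rr^3\cP_kv=\square v+T_kv+h^{\mu\nu}\pa_\mu\pa_\nu v-\rr za^\mu\pa_\mu v'-(k+1)\rr^2z^2\ph'v'.
\end{equation}
In the coordinates $(x,z)$ we put $G^{\mu\nu}=m^{\mu\nu}$, $G^{\mu z}=-\rr za^\mu/2$, $G^{zz}=\rr^3$, and
$$
\mathcal J^\alpha:=\omega_k\big(G^{\alpha\beta}\pa_\beta v\,\pa_tv-\tfrac12\delta^\alpha_0\,G^{\beta\gamma}\pa_\beta v\,\pa_\gamma v\big).
$$
The quantities $z^2\pa_{x,z}\ph$, $\pa_{x,z}h$, $\pa_{x,z}(za)$ and $a$ are $O(\Pi_0)$. Hence
\begin{equation}\label{energy}
\pa_\alpha\mathcal J^\alpha=\omega_k\Big(\rr^3\,\cP_kv\,\pa_tv+O\big(\Pi_0\,|\pa_{x,z}v|^2\big)\Big).
\end{equation}
Suppose that $v$ is of type $k$, and that $v=0$ or $v'=0$ on the brane. Then $\mathcal J^z$ vanishes at $z=0$, and also at $z=1$, because $a=0$ there.

From now on we translate time, so that the datum is given at $t_0:=r_0+1$. For $t\ge t_0$ it is supported in the cone $\cK:=\{r\le t-1\}$. Let $\tau$ be one of the two time functions $t$ and $s:=\sqrt{t^2-r^2}$. The sets $\cK\cap\{\tau_0\le\tau\le\tau_1\}$ are compact. On a level set of $\tau$ we define
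$$
\cE_n:=\sum_{|I|\le n}\int\big(|\pa_x^Iu|_0^2+|\pa_x\pa_x^Iu|_0^2+|\pa_x^Iu|_1^2\big)\,d\xx .
$$

\begin{Theorem}\label{local}
There is $c>0$ with the following property. Let $\mathring u$ be regular and supported in $\cK$. Assume that it satisfies \eqref{sys} to infinite order on $\{\tau=\tau_0\}$, that this hypersurface is space-like, and that $V_{2,0}<c$ on it. Then \eqref{sys} has, on some region $\tau_0\le\tau<\tau^*$, a unique regular solution supported in $\cK$ with the same Taylor series as $\mathring u$.

The solution extends beyond $\tau^*<\infty$ if, on $[\tau_0,\tau^*[$, the level sets are uniformly space-like, $V_{2,0}\le c/2$, and $\cE_{20}$ is bounded.

For an admissible datum and any fixed $t_1$, the solution exists on $[t_0,t_1]$ if $\ep$ is small enough, and there $\cE_{21}\lesssim\ep^2$.
\end{Theorem}

{\it Proof of Theorem \ref{local}.}
In this proof we use only translations, and we omit the index $j=0$.

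\emph{The iteration.} Let $w$ be regular and supported in $\cK$, with the Taylor series of $\mathring u$. We replace $u$ by $w$ in the coefficients of $\cP_k$ and in the right side of \eqref{sys}. Regard $z$ as the radius in $\RR^{2k+2}$. By \eqref{lift}, each component of $U_k$ must then solve a scalar wave equation with smooth coefficients on the product of $\RR^{1+3}$ with the unit ball. The boundary condition is of Dirichlet or Robin type, and the conormal derivative is proportional to $\pa_z$.

The difference $U_k-\mathring U_k$ has zero data and a source that is flat at $\tau_0$. So the classical theory \cite{Ik} gives a unique smooth solution. It is radial by uniqueness. It is supported in $\cK$, because outside $\cK$ the equation is the flat homogeneous one. This defines a map $w\mapsto u$ between regular fields, which we iterate from $\mathring u$.

The proof of Lemma \ref{comm} applies to this linear equation. Each factor now comes from $u$ or from $w$, and $\Phi_k$ adds terms that are controlled by \eqref{basic}. In each term of $\cF_I$, all the words but one have length at most $n/2$. Hence \eqref{energy} gives
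\begin{equation}\label{gron}
\cE_n[u](\tau)\le C\,\cE_n(\tau_0)+C_n\int_{\tau_0}^\tau\big(1+\cE_n[u]+\cE_n[w]\big),
\end{equation}
where $C_n$ depends on the suprema of $V_{[n/2]+2}[u]$, $V_{[n/2]+2}[w]$ and $\Pi_{[n/2]}[w]$. As in \eqref{ell}, $\Pi_n[u]$ is bounded in terms of $V_{n+2}[u]$, $V_{n+2}[w]$ and $\Pi_{[n/2]}[w]$. The Sobolev inequality gives $V_n^2\lesssim\cE_{n+2}$. Finally $\Pi_{10}[u]$ exceeds its initial supremum by at most $C(\tau-\tau_0)\sup\Pi_{11}[u]$, and in the same way $V_2$ and $\bar u$ stay close to their initial values.

It follows that $\cE_{20}$ and $\Pi_{10}$ are bounded along the iteration, on a short interval. For $n>20$, the constant $C_n$ involves only norms of lower order. By induction, all the $\cE_n$ and $\Pi_n$ are bounded on the same interval.

When $w$ is changed by $\delta w$, the change in the equation is bounded in the norm $|\cdot|_0$ by $C(|\delta w|_0+|\pa_x\delta w|_0+|\delta w|_1)$, as in \eqref{cores}. So \eqref{energy} shows that the iteration converges in the norm $\cE_0^{1/2}$, and it also gives uniqueness. The limit solves \eqref{sys} and \eqref{BC}. It has all its $\cE_n$ and $\Pi_n$ bounded, and it is smooth for $z>0$.

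\emph{Regularity at $z=0$.} The following bounds hold for $u$ and for all its derivatives in $x$. At the start we know that $zP=O(1)$, $\ph=O(\log z)$, $a=O(z)$ and $h=O(z^2)$. Thus $\Gamma_k=O(z^{-k}\log z)$. The finiteness of $|u_k|_1$ excludes the singular solution of \eqref{lift}, so that
$$
U_k'(z)=z\int_0^1\lambda^{2k+1}\Gamma_k(\lambda z)\,d\lambda=O(z^{1-k}\log z).
$$
Hence $\ph$, $U_1$ and $P$ are bounded, and $U_2=O(\log^2z)$. Now $\Gamma_k=O(\log^2z)$, and the same formula gives $U_k'=O(z\log^2z)$. The even extension of $U$ is therefore $C^1$. It satisfies
$$
U_k''(z)=\Gamma_k(z)-(2k+1)\int_0^1\lambda^{2k+1}\Gamma_k(\lambda z)\,d\lambda
$$
on $[-1,1]$, and $\Gamma_k$ contains at most one derivative in $z$. By induction $U$ is smooth.

\emph{Continuation.} For a solution with $V_2\le c$, \eqref{ell} bounds $\Pi_0$ by absorption. It then bounds $\Pi_n$ in terms of $V_{n+2}$. So \eqref{gron}, with $w=u$, bounds all the $\cE_n$ up to $\tau^*$. The previous paragraph shows that $u$ is regular up to $\tau^*$, and we start again from a Borel extension.

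Finally, for an admissible datum we have $\cE_{21}(t_0)\lesssim\ep^2$ and $\Phi_k=O(\ep)$. We may then replace $1$ by $\ep^2$ in \eqref{gron}, which gives the last assertion.
\fin

\begin{Theorem}\label{gauge}
Let $u$ be the regular solution of \eqref{sys} on $t_0\le t\le t_1$ associated with an admissible datum. Then $\cC=F$, and $g$ satisfies \eqref{E}.
\end{Theorem}

{\it Proof of Theorem \ref{gauge}.}
Put $\Xi:=\cC-F$, so that $E=-\cD\Xi$. The functions $v_1:=\Xi^\zeta$ and $v_2:=(R\,\Xi^\mu)$ are of types $1$ and $2$. They are supported in $\cK$ and flat at $t_0$.

By Theorem \ref{struct}, $v_1=0$ on the brane. Since $K=g$, the Codazzi equation gives $E^{\zeta\mu}=0$ there, that is $(\nn+2)\Xi^\mu=0$. As $\pa_\zeta R=1$ on the brane, this means $v_2'=0$.

The Bianchi identity says that $\cD\Xi-\frac12(\mathrm{tr}\,\cD\Xi)g$ is divergence free. The frame components of $\Xi^\alpha\pa_\alpha$ are $z^{3-k}v_k$, up to smooth factors. For these components, the identity is a system of second order in $z\pa_{x,z}$, with the scalar principal part $\frac12g^{\alpha\beta}\pa_\alpha\pa_\beta$. Its coefficients are smooth functions of $\bar u$, $z\pa_{x,z}\bar u$ and $(z\pa_{x,z})^2\bar u$, and these quantities are $O(z^2)$. For $\bar u=0$ the system is $\cP_kv_k=0$, $k=1,2$, as we check in the Appendix. After division by $z^2$ we obtain
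$$
|\cP_kv_k|_0\lesssim|v|_0+|\pa_xv|_0+|v|_1 .
$$
Now \eqref{energy} and the Gronwall lemma give $v=0$.
\fin

\section{Global stability of the brane}

We state the main result with the original origin of time.

\begin{Theorem}\label{main}
For every $r_0>0$ there exist $\ep_0,C>0$ such that the following holds. Let $\mathring u$ be an admissible datum of radius $r_0$ and size $\ep\le\ep_0$. Then there is a regular $u$, defined on the whole bulk $\mathcal B$, whose metric $g$ solves \eqref{E}. It agrees with $\mathring u$ to infinite order on $\{t=0\}$ and vanishes for $r\ge r_0+|t|$. It is the only such solution in the gauge $\cC=F$.

In the coordinates $(x,z)$, for $r\le r_0+|t|$ and $0<z\le1$, we have
\begin{align}
|z^2g-z^2g_0|+|\pa_{x,z}(z^2g)|&\le C\ep\,(1+|t|)^{-1},\label{dec1}\\
z^{-2}|h|+z^{-1}|a|+\|\ph'\|&\le C\ep\,(1+|t|)^{-\frac{11}8}(1+r_0+|t|-r)^{-\frac18}.\label{dec2}
\end{align}
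The metric induced on the brane is causally geodesically complete.
\end{Theorem}

The left side of \eqref{dec2} measures the Kaluza-Klein tower. In a region $r\le(1-c)|t|$ it decays like $|t|^{-3/2}$, which is the linear rate of \cite{Ba}. The compactness of the support in $\xx$ is used in the proof. The brane with a positive tension, which carries a massless graviton, is not covered.

We translate time again as in part 3. In $\cK$ we put
$$
\ka:=t/s,\qquad \bar\pa_i:=t^{-1}L_i=\pa_i+\frac{x^i}t\pa_t ,
$$
and we note that $1\le\ka\le s$. Let $\|\cdot\|_s$ be the norm of $L^2(d\xx)$ on the hyperboloid where $t^2-r^2=s^2$. We define
$$
e(v):=|\ka^{-1}\pa_tv|_0+\sum_i|\bar\pa_iv|_0+|v|_1,
$$
$$
X_{n,j}:=\sum e(Z^Iu),\qquad Y_{n,j}:=\sum|Z^I\ph|_0 ,
$$
the sums being over the words of order $(n,j)$. We have the identities
\begin{align}
\square f&=-\ka^{-2}\pa_t\pa_tf+\bar\pa_i\pa_if-\frac{x^i}t\bar\pa_i\pa_tf,\label{box}\\
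\eta^{\mu\nu}\pa_\mu f\pa_\nu\tilde f&=-\ka^{-2}\pa_tf\pa_t\tilde f-\frac{x^i}t\big(\bar\pa_if\pa_t\tilde f+\pa_tf\bar\pa_i\tilde f\big)+\bar\pa_if\,\bar\pa_i\tilde f.\label{null}
\end{align}
From \eqref{box} and \eqref{hardy} we get, for $Z^I$ of order $(n,j)$,
\begin{equation}\label{rel}
\begin{gathered}
V_{n,j}\lesssim X_{n,j}+Y_{n,j},\qquad X_{n,j}\lesssim p_{n,j}\lesssim\ka X_{n,j},\\
|\square Z^Iu|_0+\|Z^IM\|\lesssim X_{n+1,j}.
\end{gathered}
\end{equation}

For $f$ supported in $\cK$, the Sobolev inequality on hyperboloids reads $t^{3/2}|f|\lesssim\sum_{|J|\le2}\|L^Jf\|_s$ (\cite{Ho}, Lemma 7.6.1). It holds also for functions with values in a Hilbert space. We have $L_i\ka=(x^i/t)\ka$ and $[L_l,\bar\pa_i]=-(x^i/t)\bar\pa_l$, and the functions $L^J(x^i/t)$ are bounded. Therefore
\begin{equation}\label{sob}
t^{3/2}X_n\lesssim\|X_{n+2}\|_s,\qquad t^{3/2}\ka^{-1}Y_n\lesssim\|\ka^{-1}Y_{n+2}\|_s .
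\end{equation}

We put $s_0:=t_0+1$, so that $F=0$ for $s\ge s_0$. We need two facts on the flat wave equation. The first is due to Ma and Huang \cite{MH}, and the second is a variant of an estimate of \cite{LM}.

\begin{Lemma}\label{wave}
Let $f(x)$ be smooth on $\{t\ge t_0,\ s\le s_1\}$ and supported in $\cK$.

(i) For $s_0\le s\le s_1$,
$$
\|\ka^{-1}f\|_s+\sum_i\|\ka^{-1}L_if\|_s\lesssim\|f\|_{s_0}+\|\pa_xf\|_{s_0}+\int_{s_0}^s\sigma\|\square f\|_\sigma\,d\sigma .
$$

(ii) If $f=0$ near $t=t_0$ and $|\square f|\le\ka^{-3/2}s^{-3+\gamma}$ with $\gamma\ge0$, then $|f|\lesssim t^{-1}s^\gamma$.
\end{Lemma}

{\it Proof.}
(i) In the coordinates $(s,\xx)$, put $\Lambda:=s\pa_sf+2x^i\bar\pa_if+2f$. Then $s\square f=-\pa_s\Lambda+s\bar\pa_i\bar\pa_if$. Multiplying by $\Lambda$ and integrating, we find
$$
\frac12\frac d{ds}\int\big(\Lambda^2+s^2|\bar\pa f|^2\big)\,d\xx=-s\int\Lambda\,\square f\,d\xx .
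$$
It remains to note that $\ka^{-1}L_if=s\bar\pa_if$, and that $\|\ka^{-1}f\|_s\le s\|f/r\|_s\le2s\|\bar\pa f\|_s$.

(ii) Since $s$ increases along causal curves, we may assume that $\gamma=0$. With $q_\pm:=t\pm r$, the source is $O(q_+^{-9/4}q_-^{-3/4})$. The fundamental solution has a sign, so we can compare $f$ with the radial solution. This gives
$$
r|f|\lesssim\int_0^{q_-}\sigma^{-3/4}d\sigma\int_{q_-}^{q_+}\sigma^{-5/4}d\sigma\lesssim\min(1,r/q_-)\lesssim r/t .
$$
\fin

We now isolate the radion by means of the average
$$
W(x):=\int_0^1\frac{\ph}{\rr}\,z\,dz .
$$
A linear average would leave in the wave equation a product of $\ph$ with a massive field, and such a product decays too slowly. The factor $\rr^{-1}$ removes it.

\begin{Lemma}\label{radion}
Let $u$ be a regular solution of \eqref{sys} with $F=0$ and $V_{10}+\ka X_{10}\lesssim1$. For $Z^I$ of order $(n,j)$ we have
\begin{align}
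|Z^I\ph|_0&\lesssim|Z^IW|+X_{n,j}+V_{10}V_n&&(n\le20),\label{W1}\\
|\square Z^IW|&\lesssim\sum_{j_1+j_2\le j}\ka X_{10,j_1}X_{n+1,j_2}+\ka X_{10}^2Y_n&&(n\le19).\label{W2}
\end{align}
\end{Lemma}

{\it Proof.}
We have $ZW=\int\omega_0Z\ph\,dz$ with $\omega_0=z\rr^{-2}$. So, for $I$ not empty, $Z^IW=\int\omega_0Z^I\ph\,dz+O(V_{10}V_n)$. The Poincar\'e inequality on the unit disc gives \eqref{W1}, and it does so also for empty $I$. Next,
$$
\square W=\int_0^1\omega_0\big(\square\ph-2z^2\rr^{-1}\eta^{\mu\nu}\pa_\mu\ph\,\pa_\nu\ph\big)dz,\qquad \int_0^1\omega_0T_0\ph\,dz=0 .
$$
We use \eqref{div} and Theorem \ref{struct}. They show that $\square W$ is a sum of integrals, with respect to $z\,dz$, of smooth functions of $\bar u$ multiplied by one of the expressions
$$
(h,za)\,\pa_xP,\qquad z^2MP,\qquad z^2\eta^{\mu\nu}\pa_\mu\ph\,\pa_\nu\ph,\qquad z^2(h,za)PP .
$$

We apply $Z^I$, which preserves the null form and creates spectators. Suppose that words of orders $(n_1,j_1)$ and $(n_2,j_2)$ fall on the two factors of one of the first three expressions. By \eqref{hardy}, \eqref{null} and \eqref{rel}, its integral is $O(\ka X_{n_1+1,j_1}X_{n_2+1,j_2})$. The fourth expression gives one more factor $\ka X_{10}\lesssim1$. In each term, all the words but one have length at most $9$. If the long word falls on a spectator, we bound that spectator by $X_{n,j_2}+Y_n$. This proves \eqref{W2}.
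\fin

{\it Proof of Theorem \ref{main}.}
By time reversal it is enough to construct the future of the datum. By Theorem \ref{local}, the solution of \eqref{sys} exists on a neighbourhood of the compact set $\cK\cap\{t\ge t_0,\ s\le s_0\}$, with $\cE_{21}\lesssim\ep^2$. So $V_{19}\lesssim\ep$ on this set, and $\|X_{20}\|_{s_0}+\|Y_{20}\|_{s_0}\lesssim\ep$.

We fix $\delta:=10^{-3}$ and $b:=21\delta$. Let $A$ be a large constant, and take $\ep$ so small that $A^4\ep\le1$. The implicit constants below do not depend on $A$, $\ep$ or $s_1$. Assume that the solution exists for $s_0\le s\le s_1$, and that there
\begin{align}
\|X_{20,j}\|_s+s^{-1/2}\|\ka^{-1}Y_{20,j}\|_s&\le A\ep\,s^{(j+1)\delta}&&(j\le20),\label{B1}\\
\ka^{5/4}s^{3/2}X_{13,j}+t\,Y_{12,j}&\le A^2\ep\,s^{j\delta}&&(j\le12).\label{B2}
\end{align}
These bounds hold strictly at $s_0$ if $A$ is large. We are going to improve them.

\emph{Step 1: first consequences.} From \eqref{B1}, \eqref{sob} and \eqref{rel} we get the rough estimates
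\begin{equation}\label{weak}
X_{18}\lesssim A\ep\,t^{-3/2}s^b,\qquad p_{18}\lesssim A\ep\,t^{-1/2}s^{-1+b},\qquad V_{18}\lesssim A\ep\,s^{-1+b}.
\end{equation}
In particular Lemmas \ref{comm} and \ref{radion} apply. From \eqref{B2} and \eqref{ell} we get the precise estimates
\begin{equation}\label{low}
V_{12,j}+p_{11,j}+\Pi_{10,j}\lesssim A^2\ep\,t^{-1}s^{j\delta},\qquad \ka X_{13,j}\lesssim A^2\ep\,s^{-3/2+j\delta}.
\end{equation}

\emph{Step 2: the energy.} Let $Z^I$ have order $(20,j)$. In each term of $\cF_I$, all the words but one have length at most $10$. The spectators that carry short words are bounded.

Suppose first that the long word is in the core. By \eqref{cores} and \eqref{rel}, the term is bounded in the norm $|\cdot|_0$ by
$$
\sum_{j_1+j_2\le j}\Big[\big(V_{12,j_1}+\Pi_{10,j_1}\big)\,\ka X_{20,j_2}+X_{11,j_1}Y_{20,j_2}\Big].
$$
The last product comes from a core (a) in which $J_1$ is long. By \eqref{B1} and \eqref{low}, the norm $\|\cdot\|_s$ of this sum is $O(A^3\ep^2s^{-1+(j+1)\delta})$.

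Suppose now that the long word is on a spectator. Then the term is $O\big(A^4\ep^2t^{-2}s^b(X_{20}+Y_{20})\big)$, and its norm is $O(A^5\ep^3s^{-3/2+2b})$. Altogether
\begin{equation}\label{source}
\big\|\,|\cF_I|_0\big\|_s\lesssim A^3\ep^2s^{-1+(j+1)\delta}.
\end{equation}

We integrate \eqref{energy} for $v=Z^Iu_k$ between two hyperboloids. The density of the flux is
$$
\tfrac12\omega_k\big(\ka^{-2}(\pa_tv)^2+|\bar\pa v|^2+\rr^3v'^2\big)+\omega_k\,O\big((|h|+|za|)\,|\pa_{x,z}v|^2\big).
$$
We have $|\pa_xv|_0\lesssim\ka e(v)$, and $\ka^2(|h|+|za|)\lesssim\ka^2X_0\lesssim A\ep$. So the flux is equivalent to $\|e(v)\|_s^2$. The volume element is $dt\,d\xx=\ka^{-1}ds\,d\xx$, and $\ka\Pi_0\lesssim A^2\ep/s$. With \eqref{B1} and \eqref{source} we conclude that
\begin{equation}\label{I1}
\|X_{20,j}\|_s\lesssim\ep+A^3\ep^2\int_{s_0}^s\sigma^{-1+(j+1)\delta}d\sigma\lesssim\ep\,s^{(j+1)\delta}.
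\end{equation}

\emph{Step 3: the radion in $L^2$.} For $Z^I$ of order $(19,j)$, \eqref{W2}, \eqref{B1} and \eqref{low} give
$$
\|\square Z^IW\|_s\lesssim A^3\ep^2s^{-3/2+(j+1)\delta}.
$$
By Lemma \ref{wave} (i),
$$
\|\ka^{-1}Z^IW\|_s+\sum_i\|\ka^{-1}L_iZ^IW\|_s\lesssim\ep\,s^{1/2+(j+1)\delta}.
$$
Now consider a word of order $(20,j)$. If it begins with a translation, then $\ka^{-1}|Z^I\ph|_0\lesssim X_{19,j}$. Otherwise we use \eqref{W1}, in which $\|\ka^{-1}V_{10}V_{20}\|_s\lesssim A^3\ep^2$. With \eqref{I1} we obtain
\begin{equation}\label{I2}
\|\ka^{-1}Y_{20,j}\|_s\lesssim\ep\,s^{1/2+(j+1)\delta}.
\end{equation}

\emph{Step 4: the radion in $L^\infty$.} By \eqref{W2}, \eqref{weak} and \eqref{B2},
\begin{align*}
|\square Z^IW|&\lesssim A^2\ep^2\ka^{-2}s^{-3+2b}&&\text{if $Z^I$ has at most $16$ letters},\\
|\square Z^IW|&\lesssim A^4\ep^2\ka^{-3/2}s^{-3+j\delta}&&\text{if $Z^I$ has order $(12,j)$}.
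\end{align*}
We multiply $Z^IW$ by a function of $t$ that vanishes near $t_0$ and equals $1$ for $t\ge t_0+1$. On the compact set where $s\le s_0$, the resulting source is $O(\ep)$. So Lemma \ref{wave} (ii) bounds $|Z^IW|$ by $C\ep\,t^{-1}s^{2b}$ in the first case, and by $C\ep\,t^{-1}s^{j\delta}$ in the second.

By \eqref{weak} and \eqref{low}, $X_{16}+V_{10}V_{16}\lesssim A\ep\,t^{-1}$. Hence \eqref{W1} gives
\begin{equation}\label{I3}
V_{16}\lesssim A\ep\,t^{-1}s^{2b},\qquad Y_{12,j}\lesssim A\ep\,t^{-1}s^{j\delta}.
\end{equation}

\emph{Step 5: the Kaluza-Klein tower in $L^\infty$.} Let $v=Z^Iu_k$, with $Z^I$ of order $(13,j)$ and $j\le12$. By \eqref{div},
$$
\square v+T_kv=\mathcal G,
$$
where $\mathcal G$ is a sum of terms as in Lemma \ref{comm}, except that $|J_2|=13$ is now allowed in (b). All the spectators are bounded, by \eqref{weak}.

The cores (b) and (c) are $O(p_{14}^2)$. So is a core (a) in which $J_1$ contains a translation. In the remaining cores (a), the word $J_1$ consists of $j_1$ boosts, with $1\le j_1\le j$. Such a core is $O(V_{j_1,j_1}X_{13,j-j_1})$, and it occurs only if $j\ge1$. Therefore
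\begin{equation}\label{G}
s^{3/2}|\mathcal G|_0\lesssim A^2\ep^2\ka^{-1}s^{-3/2+2b}+j\,A^4\ep^2\ka^{-5/4}s^{-1+j\delta}.
\end{equation}

Let $D:=s^{-1}x^\mu\pa_\mu=\ka^{-1}\pa_t+s^{-1}x^i\bar\pa_i$ be the derivative along the rays issued from the origin. Along these rays $\ka$ is constant. We have $\square=-D^2-3s^{-1}D+s^{-2}\Delta_H$, where
$$
\Delta_H=\sum_iL_i^2-\sum_{i<l}\Big(\frac{x^i}tL_l-\frac{x^l}tL_i\Big)^2 .
$$
So $\psi:=s^{3/2}v$ satisfies, on each ray, a wave equation in the two variables $(s,z)$:
\begin{equation}\label{ray}
D^2\psi-T_k\psi=s^{-1/2}\big(\Delta_H+\tfrac34\big)v-s^{3/2}\mathcal G .
\end{equation}
By \eqref{I3}, the first term on the right is bounded in the norm $|\cdot|_0$ by
$$
Cs^{-1/2}V_{15}\lesssim A\ep\,\ka^{-1}s^{-3/2+2b}.
$$

The function $\psi$ satisfies the same boundary condition as $u_k$. We multiply \eqref{ray} by $\omega_kD\psi$ and integrate in $z$, to estimate
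$$
\mathfrak e^2:=\int_0^1\omega_k\big((D\psi)^2+\rr^3\psi'^2\big)\,dz .
$$
The variation of the coefficients contributes $O(\mathfrak e^2\sup_z|D\rr|)$. By \eqref{sup}, $\sup_z|D\rr|\lesssim\ka X_1\lesssim A\ep\,s^{-3/2+b}$, which is integrable.

A ray either enters $\cK$ at some $s\ge\max(\ka,s_0)$, with $\mathfrak e=0$, or meets $\{s=s_0\}$ inside $\cK$. In the second case $\ka\le s_0$, and $\mathfrak e\lesssim\ep$ at that point. Since $\int_\ka^\infty\sigma^{-3/2+2b}d\sigma\lesssim\ka^{-1/4}$, we deduce from \eqref{G} that
$$
\mathfrak e\lesssim(A\ep+A^4\ep^2)\,\ka^{-5/4}s^{j\delta}.
$$
Finally $e(v)\lesssim s^{-3/2}\mathfrak e+s^{-1}V_{14}$. By \eqref{I3} and $\ka\le s$, we have $s^{-1}V_{14}\lesssim A\ep\,\ka^{-5/4}s^{-3/2}$. Hence
\begin{equation}\label{I4}
X_{13,j}\lesssim A\ep\,\ka^{-5/4}s^{-3/2+j\delta}.
\end{equation}

\emph{Step 6: conclusion.} If $A$ is large enough, \eqref{I1}, \eqref{I2}, \eqref{I3} and \eqref{I4} give \eqref{B1} and \eqref{B2} with half their constants. On any bounded interval of $s$, these bounds imply the continuation criterion of Theorem \ref{local}. In particular the hyperboloids are uniformly space-like, since $\ka^2|h|\lesssim A\ep$. So the solution exists, and satisfies \eqref{B1} and \eqref{B2}, for all $s\ge s_0$. Extended by zero outside $\cK$, it is defined for all $t\ge t_0$. By Theorem \ref{gauge} it solves \eqref{E}, and its uniqueness follows from Theorem \ref{local}.

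We have $|\bar u|+|\pa_{x,z}\bar u|\lesssim V_0+\Pi_0$, so \eqref{low} gives \eqref{dec1}. The left side of \eqref{dec2} is $O(X_0)$ by \eqref{hardy}. Since $s^2\ge t(t-r)$, \eqref{B2} with $j=0$ gives \eqref{dec2}.

By \eqref{dec1}, the metric of the brane is close to $\eta$, and its Christoffel symbols are $O(\ep/t)$. Along a future causal geodesic we thus have $|\ddot t|\le C\ep\,\dot t^2/t$, and so $\dot t\lesssim t^{C\ep}$. If the geodesic is inextendible, $t$ tends to infinity along it. Since $C\ep<1$, so does the affine parameter.
\fin

\section{Compactly supported initial data}

In general relativity, the constraint equations often forbid perturbations with compact support. Here they do not, because the energy can be registered at the conformal infinity. We show this by a construction in the spirit of the quasi-spherical metrics of Bartnik \cite{Bar}. In this part $y:=z^2$, and the operators $\nabla$, $\mathrm{div}$, $\Delta$ are those of $\RR^3_\xx$.

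\begin{Theorem}\label{data}
Let $B_0(y,\xx)\in\RR^3$ be smooth, not identically zero, compactly supported in $]0,1[\times\{r<r_0\}$, and such that $\mathrm{div}B_0=0$. For small $\lambda$ there is a time-symmetric admissible datum of radius $r_0$ and size $O(\lambda)$, whose metric on $\{t=0\}$ is
\begin{equation}\label{slice}
z^{-2}\big(N^2dz^2+|d\xx+z^3B\,dz|^2\big),\qquad B=\lambda B_0+O(\lambda^2),\quad N=1+O(\lambda^2).
\end{equation}
For $\lambda\ne0$, the corresponding space-time is not locally isometric to $AdS^5$.
\end{Theorem}

{\it Proof of Theorem \ref{data}.}
For time-symmetric data, the only constraint is that \eqref{slice} has scalar curvature $-12$. The leaves $z=\mathrm{const}$ are flat. Let $\Sigma(B)$ be the trace-free symmetric part of $\nabla B$. The mean curvature of the leaves is $H=(3+z^4\mathrm{div}B)/N$, and the trace-free part of their shape operator is $z^4\Sigma(B)/N$. By the Gauss and Riccati equations, the scalar curvature is
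$$
\frac{2z}N(\pa_z-z^3B\cdot\nabla)H-\frac43H^2-\frac{z^8|\Sigma(B)|^2}{N^2}-\frac{2z^2\Delta N}N .
$$
We put $H=3+y^2\Theta$ and $N=1+y^2q$. The constraint becomes
\begin{align}
\mathrm{div}B&=N\Theta+3q,\label{c1}\\
\pa_y\Theta-\frac y2B\cdot\nabla\Theta&=\frac12\Delta q+y\Big(2q\Theta+\frac13N\Theta^2+\frac{|\Sigma(B)|^2}{4N}\Big).\label{c2}
\end{align}

We fix $\chi\in C_0^\infty(\{r<r_0\})$ with $\int\chi=1$, and we choose
$$
q:=-\frac{\int\Theta\,d\xx}{3+y^2\int\chi\Theta\,d\xx}\;\chi,\qquad B:=\lambda B_0+\mathfrak B(N\Theta+3q).
$$
Here $\mathfrak B$ is the Bogovski\u\i\ operator of the ball $\{r\le r_0\}$ (\cite{Ga}, III.3). It inverts the divergence on the functions of mean zero supported in the ball. It keeps the support in the ball, and it is bounded from $H^l$ to $H^{l+1}$ for every $l\ge0$. Our choice of $q$ makes the mean of $N\Theta+3q$ vanish, so \eqref{c1} holds.

Now \eqref{c2} is a transport equation for $\Theta$. Its velocity is controlled in $H^{l+1}$, and its right side in $H^l$, by the norm of $\Theta$ in $H^l$, for $l\ge3$. We impose $\Theta=0$ at $y=1$. For small $\lambda$, the usual iteration for transport equations gives a smooth solution on $0\le y\le1$. It is $O(\lambda^2)$, it is supported in the ball, and it vanishes near $y=1$. Integrating \eqref{c2}, we find
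$$
\int\Theta(0,\xx)\,d\xx=-\frac{\lambda^2}4\int_0^1\!\!\int y\,|\Sigma(B_0)|^2d\xx\,dy+O(\lambda^3).
$$
This is negative for small $\lambda\ne0$, because a conformal Killing field with compact support is zero. The sum of the three sectional curvatures tangent to a leaf is $-3-2z^4\Theta+O(z^8)$. The slice is totally geodesic, so the curvature of the space-time is not constant.

It remains to build $\mathring u$. At $t=0$ we take
$$
\rr=\frac1N,\qquad a^i=\frac{2z^2B^i}{N^2},\qquad m^{il}=\frac1N\Big(\delta^{il}+\frac{z^6B^iB^l}{N^2}\Big),
$$
together with $m^{00}=-1$, $m^{0i}=0$ and $a^0=0$. The induced metric is then \eqref{slice}. We choose $\pa_tm^{0i}$ and $\pa_ta^0$ so that $\cC^i=\cC^\zeta=0$, and we set the other first time derivatives equal to zero. Then $\cC^0=0$ too, and the slice is totally geodesic. By \eqref{Cform}, all these functions have the right types.

The system \eqref{lift} with $F=0$ determines the higher time derivatives. They have the right types, and they vanish for $r\ge r_0$ and near the brane. Let $\mathring u$ be a Borel sum of this series, chosen of size $O(\lambda)$. It is regular, and $E+\cD\cC$ is flat at $t=0$. As in the usual wave gauge, the constraints and $\cC=0$ imply $\pa_t\cC=0$ at $t=0$. The Bianchi identity then shows that $\cC$ is flat at $t=0$. Hence so is $E$.
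\fin

\section{Appendix}

We first prove \eqref{e0}--\eqref{e2}. We apply to the coordinates the Bochner formula
\begin{multline*}
\tfrac12\square_g\langle\nabla f,\nabla\tilde f\rangle=\langle\nabla^2f,\nabla^2\tilde f\rangle+\tfrac12\langle\nabla f,\nabla\square_g\tilde f\rangle+\tfrac12\langle\nabla\tilde f,\nabla\square_gf\rangle\\
+(E-4g)(\nabla f,\nabla\tilde f).
\end{multline*}
We shall use
$$
\nabla R=2R\nn+\nabla\ph,\qquad \square_gR=12R+\cC^\zeta+\square_g\ph,\qquad \mathrm{tr}\,S=\cC^\zeta .
$$
Differentiating $\langle\nabla\zeta,\nabla\zeta\rangle=4R^2$, we also get $\nabla^2\zeta(\nn,\cdot)=2dR$, that is $S(\nn,\cdot)=2d\ph$.

For $f=\tilde f=\zeta$, the terms of the formula are
\begin{align*}
\tfrac12\square_g(4R^2)&=64R^2+4R\,\cC^\zeta+4R\,\square_g\ph+16R\,\nn\ph+4\langle\nabla\ph,\nabla\ph\rangle,\\
\langle\nabla^2\zeta,\nabla^2\zeta\rangle&=\langle S,S\rangle+4R\,\cC^\zeta+8R\,\nn\ph+32R^2,\\
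\langle\nabla\zeta,\nabla\square_g\zeta\rangle&=48R^2+24R\,\nn\ph+2R\,\nn\cC^\zeta,
\end{align*}
and $E^{\zeta\zeta}-16R^2$. This gives \eqref{e0}.

For $f=\zeta$ and $\tilde f=x^\mu$, put $\ph^\mu:=\langle\nabla\ph,\nabla x^\mu\rangle$. Differentiating $a^\mu=\langle\nabla\zeta,\nabla x^\mu\rangle$ along $\nn$, we get $2R\,\nabla^2x^\mu(\nn,\nn)=\nn a^\mu-2a^\mu-2\ph^\mu$. Hence
\begin{align*}
\langle\nabla^2\zeta,\nabla^2x^\mu\rangle&=\langle S,S^\mu\rangle+2R\,\cC^\mu+\nn a^\mu-2a^\mu-6\ph^\mu,\\
\tfrac12\langle\nabla x^\mu,\nabla\square_g\zeta\rangle&=6a^\mu+6\ph^\mu+\tfrac12\langle\nabla x^\mu,\nabla\cC^\zeta\rangle .
\end{align*}
The two other terms are $R\,\nn\cC^\mu$ and $E^{\zeta\mu}-4a^\mu$. This gives \eqref{e1}.

For $f=x^\mu$ and $\tilde f=x^\nu$, the definition of $S^\mu$ gives
$$
\langle\nabla^2x^\mu,\nabla^2x^\nu\rangle=\langle S^\mu,S^\nu\rangle-2\nn g^{\mu\nu}-2g^{\mu\nu}-\frac{a^\mu a^\nu}{2R^2}.
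$$
On the other hand, since $g^{\mu\nu}=m^{\mu\nu}/R$,
\begin{multline*}
2R\big(\tfrac12\square_g+2\nn+6\big)g^{\mu\nu}=\square_gh^{\mu\nu}-\frac2R\langle\nabla\ph,\nabla h^{\mu\nu}\rangle\\
-g^{\mu\nu}\Big(\cC^\zeta+\square_g\ph-4\nn\ph-\frac2R\langle\nabla\ph,\nabla\ph\rangle\Big).
\end{multline*}
These two identities give \eqref{e2}.

Finally we compute the system used in the proof of Theorem \ref{gauge}, for $g=g_0$. With $\xi:=-\log z$ we have $g_0=d\xi^2+e^{2\xi}\eta$. Put $v^\mu:=\zeta\,\Xi^\mu$, $v:=\Xi^\zeta/2$ and $d:=\pa_\mu v^\mu$, and move the indices of $v^\mu$ and $\pa_\mu$ with $\eta$. The tensor $\mathcal T:=\cD\Xi-\frac12(\mathrm{tr}\,\cD\Xi)g_0$ has the components
$$
\mathcal T^\xi_\xi=\tfrac12e^{-2\xi}(\pa_\xi v-4v-d),\qquad \mathcal T^\xi_\mu=\tfrac12\big(e^{-2\xi}\pa_\mu v+\pa_\xi v_\mu\big),
$$
$$
\mathcal T^\mu_\nu=\tfrac12e^{-2\xi}\big(\pa^\mu v_\nu+\pa_\nu v^\mu-(\pa_\xi v+2v+d)\delta^\mu_\nu\big).
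$$
Its divergence is given by
\begin{align*}
(\pa_\xi+4)\mathcal T^\xi_\nu+\pa_\mu\mathcal T^\mu_\nu&=\tfrac12\big(\pa_\xi^2+4\pa_\xi+e^{-2\xi}\square\big)v_\nu,\\
(\pa_\xi+4)\mathcal T^\xi_\xi+e^{-2\xi}\pa^\mu\mathcal T^\xi_\mu-\mathcal T^\mu_\mu&=\tfrac12e^{-2\xi}\big(\pa_\xi^2+2\pa_\xi+e^{-2\xi}\square\big)v .
\end{align*}
Since $\pa_\xi=-z\pa_z$, the two operators in parentheses are $z^2\cP_2$ and $z^2\cP_1$, taken at $\bar u=0$.

\end{document}
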